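\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\title{Geometric boundaries without symmetry, and the Klein quartic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost all closed arithmetic hyperbolic surfaces of large genus bound geometrically, and we determine their number up to a sub-exponential factor. In fact every surface covering the $(2,3,7)$-orbifold bounds, including the Klein quartic. For $n\geq3$, every closed arithmetic hyperbolic $n$-manifold of simplest type over a field other than $\Q$ has super-exponentially many finite covers that bound geometrically and have trivial isometry group.
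\end{abstract}

\maketitle

\section{Introduction}

Rokhlin showed that the oriented cobordism group vanishes in dimension three. The corresponding problem in hyperbolic geometry is far more rigid, because the boundary is required to be totally geodesic.

Below, hyperbolic manifolds are closed, oriented and connected unless we say otherwise. Such an $n$-manifold \emph{bounds geometrically} if it is isometric to the boundary of a compact oriented hyperbolic $(n+1)$-manifold with totally geodesic boundary.

Long and Reid found that the $\eta$-invariant obstructs bounding in dimension three \cite{LR1}, and constructed geometric boundaries in all dimensions \cite{LR2}. Kolpakov, Reid and Slavich \cite{KRS} embedded a large class of arithmetic manifolds as totally geodesic hypersurfaces. Chu and Kolpakov \cite{CK} proved that the number of arithmetic $n$-manifolds of volume $\leq x$ that bound geometrically is $\asymp x^x$, meaning that it lies between $x^{ax}$ and $x^{bx}$ for some $a,b>0$ and all large $x$. For arithmetic surfaces of genus $\leq g$ their bounds are $(cg)^{g/8}$ and $(c'g)^{2g}$. Kolpakov, Riolo and Slavich \cite{KRiS} later obtained super-exponentially many commensurability classes of non-arithmetic boundaries. Further examples appear in \cite{F,FKR}.

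The counting results above rest on symmetry. One cuts an $(n+1)$-manifold along a hypersurface $M$ and closes up one side by a fixed point free orientation-reversing involution of $M$. Chu and Kolpakov point out that they know of no geometric boundary lacking such an involution. A test case is the Klein quartic, which has none. Whether it bounds was asked by Zimmermann and in \cite{KRS}, and is recorded as open in \cite{F}. We shall remove the need for symmetry by computing in a cobordism group of hyperbolic manifolds.

Let $k\neq\Q$ be a totally real number field with ring of integers $\mathcal O_k$. Let $f$ be a quadratic form over $k$ of signature $(n,1)$ whose other conjugates are positive definite. We call a subgroup of $\SO^+(f,k)$ commensurable with $\SO^+(f,\mathcal O_k)$ a \emph{standard lattice}. It is cocompact, and if it is torsion-free we call the quotient a \emph{standard manifold}. Every arithmetic manifold of simplest type over $k$ has a standard finite cover, and is itself standard if $n$ is even \cite{KRS}. For closed manifolds with $n\geq4$, the condition $k\neq\Q$ is automatic.

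\begin{prop}\label{torsion}
Let $M$ be a standard $n$-manifold, $n\geq2$. Then some positive number of copies of $M$, all with the same orientation, form the totally geodesic boundary of a compact oriented hyperbolic $(n+1)$-manifold.
\end{prop}

\begin{prop}\label{free}
Let $M$ be a standard manifold containing $r\geq2$ disjoint two-sided connected totally geodesic hypersurfaces whose union has connected complement. Then at least
\[
x^{\left(\frac{r-1}{\vol(M)}-o(1)\right)x}
\]
non-isometric covers of $M$ of volume $\leq x$ bound geometrically. If $\Isom(M)$ is trivial, these covers can be taken to have trivial isometry group.
\end{prop}

This is the exponent that Lubotzky's method \cite{Lu} gives for covers with no bounding condition at all. Our main results are the following.

\begin{teo}\label{asym}
Let $M$ be a closed arithmetic $n$-manifold of simplest type over a field $k\neq\Q$, with $n\geq3$. Let $\beta_M(x)$ be the number of non-isometric covers of $M$ of volume $\leq x$ that bound geometrically and have trivial isometry group. Then $\beta_M(x)\asymp x^x$.
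\end{teo}

Thus the growth rate of \cite{CK} is attained over every such $M$, by manifolds that are not orientation covers. For surfaces we can say much more.

\begin{teo}\label{hurwitz}
Every closed orientable hyperbolic surface covering the $(2,3,7)$-orbifold bounds geometrically. In particular, so do the Klein quartic and all other Hurwitz surfaces.
\end{teo}

\begin{teo}\label{count}
Let $\mathrm{AS}(g)$ be the number of non-isometric closed orientable arithmetic surfaces of genus $\leq g$, and let $\alpha(g)$ be the number of those that bound geometrically. Then
\[
\alpha(g)=\Big(\big(\tfrac{84}{e}+o(1)\big)\,g\Big)^{2g}
\qquad\text{and}\qquad
1-\frac{\alpha(g)}{\mathrm{AS}(g)}\leq\Big(\tfrac47+o(1)\Big)^{2g}.
\]
In particular, $\alpha(g)\sim\mathrm{AS}(g)$.
\end{teo}

\begin{rem}
Theorem~\ref{count} is the optimal form of the counting theorem in dimension two. For $n\geq3$ one would like to know that bounding manifolds have the same \emph{constant} in the exponent as all standard manifolds. We do not prove this, and Proposition~\ref{free} is our best result in that direction. We also do not treat cusped manifolds, nor decide whether every closed arithmetic surface bounds.
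\end{rem}

The main tool, Lemma~\ref{cp}, is a hyperbolic analogue of the controlled cutting and pasting of \cite{KKNO}. Its proof uses orthogonal hypersurfaces and separability in the manner of \cite{BHW,KRiS}. Proposition~\ref{torsion} combines Burnside's marks with a theorem of Wilton and Zalesskii \cite{WZ}. For surfaces we adapt the stabilisation argument of Livingston \cite{Li} and Dunfield--Thurston \cite{DT}.

\section{Constructing cobordisms by cutting and pasting}

\subsection{The cobordism group}
Write $\overline M$ for $M$ with the opposite orientation. Take the free abelian group on the oriented isometry classes of hyperbolic $n$-manifolds. Divide it by all sums $M+\overline M$, and by the boundaries $\partial W$ of all compact oriented hyperbolic $(n+1)$-manifolds with totally geodesic boundary. We write $[M]$ for the class in the quotient of a possibly disconnected manifold $M$.

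\begin{lemma}\label{zero}
If $M$ is connected and $[M]=0$, then $M$ bounds geometrically.
\end{lemma}

\begin{proof}
Modulo the relations $A+\overline A$ we have $-\partial W=\partial\overline W$. So modulo these relations $M$ equals a single boundary $\partial W$, with $W$ possibly disconnected. The relations preserve the number of copies of $A$ minus the number of copies of $\overline A$ when $A\not\cong\overline A$. They preserve the parity of the number of copies when $A\cong\overline A$. Hence $\partial W$ consists of $M$ and some pairs $A\sqcup\overline A$. Glue the two members of each pair together, and keep the component containing $M$.
\end{proof}

\subsection{Embeddings}
A standard lattice is word-hyperbolic and virtually compact special \cite{BHW,HW2}. Its convex cocompact subgroups are therefore separable and virtually compact special \cite{HW1}. A torsion-free virtually compact special group has torsion-free profinite completion \cite[Proposition 3.2]{WZ}.

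\begin{lemma}[Embedding Lemma]\label{embed}
Let $K$ be a torsion-free convex cocompact subgroup of a standard lattice $\Lambda<\Isom(\HH^m)$, and let $C\subset\HH^m/K$ be compact. Then there is a torsion-free finite-index subgroup $\Lambda_1<\Lambda$ containing $K$ such that $C$ embeds in $\HH^m/\Lambda_1$.
\end{lemma}

\begin{proof}
All finite-index subgroups of $K$ are separable in $\Lambda$. So the closure of $K$ in $\widehat\Lambda$ is $\widehat K$, which is torsion-free. There are finitely many conjugacy classes of non-trivial torsion elements in $\Lambda$. Their conjugates in $\widehat\Lambda$ form a compact set disjoint from $\widehat K$, and hence from some open subgroup containing $\widehat K$. This gives a torsion-free finite-index subgroup containing $K$. By separability and Scott's criterion \cite{Sc}, $C$ embeds in a further finite cover.
\end{proof}

A standard lattice $\Delta<\SO^+(f,k)$ preserves an $\mathcal O_k$-lattice $L$. Let $\Lambda$ be the stabiliser of $L\oplus\mathcal O_k$ in $\SO^+(f\oplus\langle1\rangle,k)$. This is a standard lattice containing $\Delta$, and $\Delta$ preserves the hyperplane $\HH^n\subset\HH^{n+1}$ and its two sides. Applying Lemma~\ref{embed} in $\Lambda$, we recover a fact from \cite{KRS}: every standard $n$-manifold is a two-sided totally geodesic hypersurface in a standard $(n+1)$-manifold.

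We shall embed more complicated spaces as well. Take finitely many closed hyperbolic $(m-1)$-manifolds, called \emph{horizontal}. Take finitely many compact hyperbolic manifolds with totally geodesic boundary, called \emph{vertical}, where intervals are allowed. Attach the boundary components of the vertical manifolds isometrically to disjoint totally geodesic submanifolds of the horizontal ones, and suppose that the resulting space $Z$ is connected. Its universal cover $\widetilde Z$ is a tree of horizontal and vertical \emph{pieces}, which meet along \emph{seams}.

We call $Z$ a \emph{scaffold} if it comes with a developing map $\widetilde Z\to\HH^m$ with the following properties:
\begin{itemize}
\item it is equivariant under a homomorphism from $\pi_1Z$ to a standard lattice, called the holonomy;
\item it embeds each piece isometrically, and sends horizontal pieces onto hyperplanes;
\item adjacent pieces meet orthogonally along their seam.
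\end{itemize}

\begin{lemma}[Scaffold Lemma]\label{tree}
Suppose that distinct seams are at distance at least $\delta$ in each horizontal piece, and at least $2R$ in each vertical piece, where $\sinh R\,\sinh(\delta/3)>1$. Then the developing map is injective, and the holonomy is faithful with torsion-free convex cocompact image. Moreover, two horizontal pieces that are not joined by a vertical piece are at distance greater than $2R$.
\end{lemma}

\begin{proof}
Let $\pi_P$ be the nearest-point projection to a horizontal piece $P$. A vertical piece attached to $P$ along a seam $s$ lies in $\pi_P^{-1}(s)$. The \emph{branch} at $s$ is the union of this piece and all the pieces beyond it.

Let $s\subset P$ and $s'\subset P'$ be seams of one vertical piece. Their common perpendicular lies in that piece, so it is perpendicular to $P$ and $P'$. Let $B(s,s')$ be the closed half-space that contains $P'$ and is bounded by the perpendicular bisector of this segment. It is at distance at least $R$ from $P$. Hence $\pi_P$ maps it into the $\varepsilon$-neighbourhood of $s$, where $\sinh\varepsilon\sinh R=1$. Note that $\varepsilon<\delta/3$.

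Let $t\neq s'$ be a seam of $P'$. Under $\pi_{P'}$, the vertical piece at $t$ and all the half-spaces $B(t,t')$ map into the $\varepsilon$-neighbourhood of $t$. The half-space $B(s',s)$ maps into the $\varepsilon$-neighbourhood of $s'$. So the former sets lie in the interior of $B(s,s')$. By induction, all pieces beyond $s'$ lie in $B(s,s')$. Consequently:
\begin{equation}\label{branch}
\text{the branch at $s$ meets $P$ only in $s$, and projects into the $\varepsilon$-neighbourhood of $s$.}
\end{equation}
Given points in different pieces, apply \eqref{branch} to a horizontal piece on the path of pieces joining them. This proves injectivity, and hence faithfulness. The group $\pi_1Z$ is torsion-free, being the fundamental group of a graph of torsion-free groups.

The last assertion follows from the nesting of the half-spaces. A segment joining the two pieces crosses the bisectors in the first and last vertical pieces between them. These bisectors are disjoint, and each is at distance at least $R$ from the corresponding end.

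Finally, let $u,v\in\widetilde Z$, and let $s\subset P$ be a seam crossed by the path of pieces joining them, say with $v$ in the branch at $s$. By \eqref{branch}, either $u\in P$, or $\pi_P(u)$ and $\pi_P(v)$ are at least $\delta/3$ apart. In both cases the geodesic $[u,v]$ passes within a distance depending only on $\delta$ of $\pi_P(v)$, and so of $s$. Consecutive seams lie in a common convex piece. Hence $[u,v]$ stays uniformly close to $\widetilde Z$. The holonomy group thus acts cocompactly on a quasiconvex set, and is convex cocompact.
\end{proof}

\subsection{Cutting and pasting}
Let $\Delta$ be a standard lattice and $O=\HH^n/\Delta$, with $n\geq2$. A \emph{wall} is a map $\Sigma=\widetilde\Sigma/S\to O$, where $\widetilde\Sigma$ is a co-oriented hyperplane and $S<\Delta$ acts on it freely and cocompactly, preserving the co-orientation.

Let $M\to O$ be a finite, possibly disconnected, manifold cover. Let $\Sigma_1,\dots,\Sigma_d\subset M$ be disjoint embedded lifts of one wall. For a permutation $z\in S_d$, cut $M$ along these lifts and glue the negative side of $\Sigma_i$ to the positive side of $\Sigma_{z(i)}$ by the identity of $\Sigma$. The result $M^z$ again covers $O$.

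\begin{lemma}[Cut-and-Paste Lemma]\label{cp}
There is a class $\tau$, depending only on the wall and satisfying $2\tau=0$, such that $[M^z]=[M]$ for even $z$, and $[M^z]=[M]+\tau$ for odd $z$.
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be two covers, containing lifts $\Sigma_1,\Sigma_2$ and $\Sigma_1',\Sigma_2'$ respectively, and let $z=(12)$. It suffices to show that
\begin{equation}\label{skk}
[M^z]-[M]=[(M')^z]-[M'].
\end{equation}
Indeed, call the common value $\tau$. Taking $M'=M^z$ gives $2\tau=0$, and the general case follows by factoring a permutation into transpositions.

Let $\delta>0$ be a lower bound for the distances between distinct lifts of these hypersurfaces to the universal covers of the components of $M$ and $M'$. Choose $R$ as in Lemma~\ref{tree}.

Let $\Lambda\supset\Delta$ be as above, and let $V\subset\HH^{n+1}$ be the hyperplane meeting $\HH^n$ orthogonally in $\widetilde\Sigma$. The normal line of $\widetilde\Sigma$ is the fixed subspace of $S$, so it is defined over $k$. Hence the stabiliser in $\Lambda$ of $V$ and its sides acts on $V$ as a standard lattice containing $S$. By Lemma~\ref{embed}, it has a torsion-free finite-index subgroup $A\supset S$ such that the closed $R$-neighbourhood of $\Sigma$ in $V/S$ embeds in $V/A$.

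Cut $V/A$ along $\Sigma$ to obtain a possibly disconnected manifold $H$. It has two boundary components: $\partial_+H$, near which $H$ lies above $\HH^n$, and $\partial_-H$, near which it lies below. Take two copies $H_1,H_2$ of $H$. Attach $\partial_+H_i$ to $\Sigma_i\subset M$, and $\partial_-H_i$ to $\Sigma_i'\subset M'$.

All these parts map compatibly to the orbifold $\HH^{n+1}/\Lambda$. So each component of the resulting space is a scaffold satisfying the hypotheses of Lemma~\ref{tree}. By Lemma~\ref{embed}, the whole space embeds in a closed oriented, possibly disconnected, hyperbolic $(n+1)$-manifold.

Cut this manifold along $M$ and $M'$. The boundary consists of an upper and a lower copy of each, and we orient so that upper copies count positively. The hypersurfaces $H_i$ are disjoint, two-sided and orthogonal to the boundary. They meet it only in the upper copy of $M$ and the lower copy of $M'$.

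Now cut along $H_1$ and $H_2$ and reglue crosswise. We obtain a compact oriented hyperbolic manifold with totally geodesic boundary
\[
M^z\sqcup\overline M\sqcup M'\sqcup\overline{(M')^z}.
\]
This proves \eqref{skk}.
\end{proof}

\section{Constructing cobordisms from finite quotients}

In this section we prove Proposition~\ref{torsion} by showing that $[M]$ has finite order.

Embed $M$ in a standard $(n+1)$-manifold. If $M$ separates, it bounds. Otherwise, cutting along $M$ gives a connected manifold $W$ with $\partial W=M\sqcup\overline M$. Let $G=\pi_1W$, and let $P_1,P_2$ be its boundary subgroups, with $P_1=\pi_1M$.

The group $G$ is convex cocompact, so it is word-hyperbolic and virtually compact special. Distinct boundary hyperplanes of $\widetilde W$ are at positive distance, so $\{P_1,P_2\}$ is a malnormal family of quasiconvex subgroups. By \cite[Theorem 3.3 and Corollary 3.4]{WZ}, the closures of such a family are malnormal in $\widehat G$. That is,
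\begin{equation}\label{mal}
\widehat P_1\cap g\widehat P_2g^{-1}=1\quad(g\in\widehat G),\qquad
\widehat P_1\cap g\widehat P_1g^{-1}=1\quad(g\in\widehat G\setminus\widehat P_1).
\end{equation}

A reflection $s$ in a $k$-rational hyperplane of $\HH^n$ commensurates $P_1$ and normalises $P'=P_1\cap sP_1s^{-1}$. Hence $M'=\HH^n/P'$ satisfies $2[M']=0$. Let $d=[P_1:P']$, and let $N$ be the normal core of $P'$ in $P_1$.

Since $N$ is separable, there is a finite-index normal subgroup $G_0<G$ with $G_0\cap P_1\subset N$. Put $G_1=G_0P_1$. The quotient map $P_1\to P_1/N$ extends to a homomorphism $\lambda\colon G_1\to P_1/N$ that kills $G_0$.

By \eqref{mal}, the compact set $\{p\in\widehat P_1:\lambda(p)\neq1\}$ is disjoint from the compact set
\[
\bigcup_{g\in\widehat G}g\widehat P_2g^{-1}\ \cup\ \bigcup_{g\in\widehat G\setminus\widehat G_1}g\widehat P_1g^{-1}.
\]
The two sets therefore have disjoint images in some finite quotient $Q$ of $G$, whose kernel we may take inside $G_0$. Denoting images in $Q$ by bars, we have
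\begin{equation}\label{finite}
\lambda(\bar P_1\cap g\bar P_2g^{-1})=1\quad(g\in Q),\qquad
\lambda(\bar P_1\cap g\bar P_1g^{-1})=1\quad(g\in Q\setminus\bar G_1).
\end{equation}

For a subgroup $U\leq\bar P_1$, put $y(U)=|(P_1/P')^U|-d$, where the superscript denotes fixed points. This number depends only on the conjugacy class of $\lambda(U)$, and vanishes when $\lambda(U)=1$.

Suppose that $U$ and $gUg^{-1}$ both lie in $\bar P_1$. If $g\in\bar G_1$, their images under $\lambda$ are conjugate. Otherwise both images are trivial by \eqref{finite}. So $y$ extends to a conjugation-invariant function on all subgroups of $Q$, equal to zero on those not conjugate into $\bar P_1$. By \eqref{finite} again, $y$ vanishes on all subgroups of $\bar P_2$.

We now use Burnside's theorem on marks. The functions $U\mapsto|X^U|$, for finite $Q$-sets $X$, span the conjugation-invariant functions over $\Q$. Moreover, a finite set with a group action is determined by its fixed point numbers.

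There are thus an integer $m\geq1$ and finite $Q$-sets $X,X'$ with $m\,y(U)=|X^U|-|X'^U|$ for all $U$. Then $X\cong X'$ as $P_2$-sets. As $P_1$-sets, $X$ together with $md$ fixed points is isomorphic to $X'$ together with $m$ copies of $P_1/P'$. The associated covers of $W$ give
\[
0=[\partial W_X]-[\partial W_{X'}]=m\big([M']-d[M]\big).
\]
Hence $2md\,[M]=0$.

If $M\cong\overline M$, then $W$ itself has the boundary required by Proposition~\ref{torsion}. Otherwise, the proof of Lemma~\ref{zero} applies to $2md$ copies of $M$. \qed

\section{Constructing geodesic boundaries without symmetry}

\subsection{Alternating covers}
Call a subgroup of index $d$ \emph{alternating} if the permutation group induced on its cosets contains $A_d$. The next lemma controls isometries between the corresponding covers. Similar uses of the congruence topology appear in \cite{BL,BGLS}.

\begin{lemma}[Rigidity Lemma]\label{rigid}
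For each standard lattice $\Gamma$ there is $d_0$ with the following property. If $\Gamma'<\Gamma$ is alternating of index $d\geq d_0$, and $\Gamma'\subset g\Gamma g^{-1}$ for an isometry $g$ of $\HH^n$, then $g$ normalises $\Gamma$.
\end{lemma}

\begin{proof}
The isometry $g$ commensurates $\Gamma$. The commensurator acts by the adjoint representation on the Lie algebra of $\SO(f)$ over $k$ \cite{Bo}. We view this Lie algebra as $\Q^N$. The group $\Gamma$ preserves a $\Z$-lattice $L\subset\Q^N$, and has finite index $j$ in the stabiliser $\Gamma^*$ of $L$ in the commensurator. Since $\Gamma'$ is maximal in $\Gamma$, the group $\Gamma\cap g\Gamma^*g^{-1}$ is either $\Gamma$ or $\Gamma'$.

In the first case $[\Gamma:\Gamma\cap g\Gamma g^{-1}]\leq j$. If $d>j$, maximality gives $\Gamma\subset g\Gamma g^{-1}$, and equality follows by comparing covolumes.

In the second case $\Gamma'$ is the stabiliser of $gL$ in $\Gamma$. So it contains the kernel of $\Gamma\to\GL(L/aL)$ for some integer $a\geq1$. For $d\geq5$, the simple group $A_d$ is then a section of $\GL_N(\mathbb F_p)$ for some prime $p$. Choose $\ell\in\{2,3\}$ different from $p$. Every $\ell$-subgroup of $\GL_N(\mathbb F_p)$ is monomial over $\overline{\mathbb F}_p$, and so has at most $N+\log_2N!$ generators. But $A_d$ contains $(\Z/\ell)^{\lfloor d/4\rfloor}$. This bounds $d$.
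\end{proof}

In particular, every isometry between alternating covers of large degree descends to the base.

\begin{proof}[Proof of Proposition~\ref{free}]
Let $m$ be the order of $[M]$, and let $d$ be a large multiple of $m$. Given $z_1,\dots,z_r\in A_d$, take $d$ copies of $M$ and reglue along the $i$-th hypersurface by $z_i$. By Lemma~\ref{cp}, the resulting cover has class $d[M]=0$. If the $z_i$ generate $A_d$, the cover is connected, and so it bounds by Lemma~\ref{zero}.

By Dixon's theorem \cite{Di} there are $(1-o(1))(d!/2)^r$ generating tuples. Two of them give isomorphic covers only if they are conjugate in $S_d$. By Lemma~\ref{rigid}, at most $|\Isom(M)|$ of these covers are isometric to a given one. We obtain at least $c\,(d!)^{r-1}$ isometry classes of volume $d\,\vol(M)$, with $c>0$ independent of $d$. This gives the stated bound.

If $\Isom(M)$ is trivial, every isometry of such a cover is a deck transformation. It is then the identity, because $A_{d-1}$ is self-normalising in $A_d$.
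\end{proof}

\subsection{Removing the isometries}
We now prove Theorem~\ref{asym}. The upper bound is \cite[Theorem 1.1]{BGLS}. For the lower bound, we may assume that $M=\HH^n/\Gamma$ is standard. By Proposition~\ref{free}, it suffices to find one finite cover with trivial isometry group that satisfies its hypothesis with $r=2$.

Choose a $k$-rational hyperplane $\Pi$, and let $S<\Gamma$ be the stabiliser of $\Pi$ and its sides. The manifold $\Sigma=\Pi/S$ is closed, and its isometry group is finite since $n\geq3$.

There are arbitrarily long geodesic arcs in $M$ perpendicular to $\Sigma$ at both ends, on prescribed sides, with endpoints arbitrarily close to prescribed points. To see this, consider the ideal endpoints of the two prescribed normal rays of $\Pi$. Choose $t\in\Gamma$ whose attracting and repelling fixed points are close to them. Then take the common perpendicular of $\Pi$ and $t^j\Pi$ for large $j$.

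Form a scaffold $Z$ from two copies $\Sigma_1,\Sigma_2$ of $\Sigma$ and three such arcs. For $i=1,2$, the arc $\eta_i$ joins the two sides of $\Sigma_i$. The arc $\eta_3$ joins $\Sigma_1$ to $\Sigma_2$. We choose the six endpoints in small, fixed, well-separated open sets, so that $\delta$ is fixed before the lengths are chosen. We may then arrange that:
\begin{itemize}
\item one endpoint $p$ of $\eta_1$ has trivial stabiliser in $\Isom(\Sigma)$, and the other is not in the orbit of $p$;
\item $\eta_1$ has length $2R$, with $R$ as in Lemma~\ref{tree}, while $\eta_2$ and $\eta_3$ are strictly longer.
\end{itemize}

The holonomy group is $K\cong S*S*\Z*\Z$. By Lemmas~\ref{tree} and~\ref{embed}, the closed $(2R+\operatorname{diam}\Sigma)$-neighbourhood $C$ of $Z$ in $\HH^n/K$ embeds in a finite cover $M_1$ of $M$. The arcs show that $M_1\setminus(\Sigma_1\cup\Sigma_2)$ is connected.

\begin{lemma}\label{marker}
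An isometry $\psi$ of $M_1$ that fixes the class of $\Sigma_1$ in $H_{n-1}(M_1;\Z/2)$ is the identity.
\end{lemma}

\begin{proof}
Close up $\eta_1$ by a path in $\Sigma_1$. The resulting loop has odd intersection number with $\Sigma_1$, and even intersection number with $\Sigma_2$. It therefore meets $\psi(\Sigma_1)$. So $\psi(\Sigma_1)$ lies in $C$ and lifts to $\HH^n/K$.

The fundamental group of $\psi(\Sigma_1)$ is non-cyclic and freely indecomposable. By Kurosh's theorem, it is conjugate into one of the two factors $S$. Comparing limit sets shows that $\psi(\Sigma_1)$ is $\Sigma_1$ or $\Sigma_2$. The intersection numbers exclude $\Sigma_2$.

Now $\psi(\eta_1)$ also lies in $C$. It lifts to a common perpendicular of length $2R$ between two horizontal pieces of $\widetilde Z$. By Lemma~\ref{tree}, these are joined by a vertical piece, which must be a lift of $\eta_1$. Hence $\psi(\eta_1)=\eta_1$. By the choice of endpoints, $\psi$ fixes $p$, and so it is the identity on $\Sigma_1$ and on $\eta_1$. Thus $\psi$ is the identity.
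\end{proof}

Let $d$ be large and odd. Take $d$ copies of $M_1$, and reglue along $\Sigma_1$ by $(12)$ and along $\Sigma_2$ by $(12\cdots d)$. We obtain a connected cover $M_2$ with monodromy group $S_d$. The sign of its monodromy is the class dual to $\Sigma_1$ modulo $2$.

By Lemma~\ref{rigid}, an isometry of $M_2$ descends to an isometry of $M_1$, which must preserve this sign. By Lemma~\ref{marker}, the original isometry is a deck transformation, and hence trivial.

Finally, the $2d$ lifts of $\Sigma_1$ and $\Sigma_2$ cut $M_2$ into $d$ parts. So two of them, chosen outside a spanning tree of the dual graph, have connected complement. This proves Theorem~\ref{asym}. \qed

\section{Constructing geodesic boundaries from the triangle group}

Let $\Delta=\langle a,b,c\mid a^2=b^3=c^7=abc=1\rangle$ and $O=\HH^2/\Delta$. The group $\Delta$ is perfect, and it is a standard lattice over $\Q(\cos\frac{2\pi}7)$ \cite{T}.

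Call a permutation action of a Fuchsian group \emph{smooth} if no non-trivial element of finite order fixes a point. Smooth actions are those whose associated covers are surfaces, possibly disconnected.

We shall use the following result of Liebeck and Shalev \cite{LS}. Fix a cocompact Fuchsian group of signature $(h;m_1,\dots,m_r)$. Let $C_i\subset S_d$ be conjugacy classes consisting of $m_i$-cycles and a bounded number of fixed points, and suppose that the product of their signs is $1$. As $d\to\infty$, the number of homomorphisms to $S_d$ sending the $i$-th elliptic generator into $C_i$ for every $i$ is
\begin{equation}\label{ls}
(d!)^{2h-1}\,|C_1|\cdots|C_r|\;e^{o(d)}.
\end{equation}
Moreover, the proportion of them whose image contains $A_d$ tends to $1$.

\subsection{Covers of the same degree}
Recall that $H_2(A_d;\Z)=\Z/2$ for $d\geq8$. Let $\widetilde A_d$ be the corresponding double cover.

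\begin{lemma}\label{stable}
Let $B\to O$ be a connected finite orbifold cover of genus at least $2$. Let $\rho_1,\rho_2\colon\pi_1B\to A_d$ be smooth actions with $d\geq8$, and let $F_1,F_2$ be the associated surfaces. Suppose that either
\begin{enumerate}
\item[(a)] $B$ has no cone points, $\rho_1$ lifts to $\widetilde A_d$, and $\rho_2$ is trivial; or
\item[(b)] $B$ has a cone point of order $2$.
\end{enumerate}
Then $[F_1]=[F_2]$.
\end{lemma}

\begin{proof}
\emph{Step 1: moves.} Consider disjoint simple closed curves in an orbifold cover of $O$ that avoid the cone points and have connected complement. Suppose that two smooth actions with values in $A_d$ are trivial on these curves and agree on their complement. Then the associated surfaces have the same class.

Indeed, we may change the gluing permutation along one curve at a time. That curve is non-separating, so it is isotopic to a simple closed geodesic avoiding the cone points. The change is a regluing of its $d$ lifts by an even permutation, and Lemma~\ref{cp} applies.

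\emph{Step 2: adding handles.} Choose a one-holed torus in $B$ with geodesic boundary and no cone points. Let $\gamma$ be a non-separating simple closed geodesic in it. By Lemma~\ref{embed}, the one-holed torus embeds in a closed surface covering $O$. Passing to cyclic covers dual to $\gamma$, we find surfaces $E\to O$ of arbitrarily large genus containing a non-separating copy of $\gamma$. Fix a simple closed geodesic $\beta\subset E$ crossing $\gamma$ once.

Cut $B$ and $E$ along $\gamma$ and reglue crosswise. The result covers $O$. Topologically it is $B$ with $\operatorname{genus}(E)-1$ new handles, namely those of $E\setminus(\gamma\cup\beta)$. Extend $\rho_i$ trivially over these handles.

Put $w=\rho_i(\gamma)$. Let $E_w$ be obtained by regluing $d$ copies of $E$ along $\beta$, so that the monodromy along $\gamma$ is $w$. Since $w$ is even, $[E_w]=d[E]$.

The surface associated with the extended action is obtained from $F_i\sqcup E_w$ by one crosswise regluing for each cycle of $w$, along the corresponding multiple of $\gamma$. Each regluing adds a class $\tau$ from Lemma~\ref{cp}. Repeat the construction along $\gamma$ with a second copy of $E$. Every class $\tau$ now occurs twice, and so cancels.

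We have obtained an orbifold $B^*\to O$, homeomorphic to $B$ with $q$ new handles, where $q$ can be arbitrarily large. The trivial extensions $\rho_i^*$ define surfaces of class $[F_i]+2d[E]$. It remains to compare these two surfaces.

\emph{Step 3: a topological cobordism.} Let $B^\circ$ be $B$ with small discs around the cone points removed. Let $X=K(A_d\times A_d,1)$, and let $D\subset X$ be a $K(A_d,1)$ representing the diagonal subgroup.

On each boundary circle of $B^\circ$, the two monodromies have the same cycle type, with repeated cycle lengths. They are therefore conjugate in $A_d$. So $(\rho_1,\rho_2)$ is induced by a map $(B^\circ,\partial B^\circ)\to(X,D)$. Since $A_d$ is perfect, this map has a fundamental class in
\[
H_2(X,D)\cong(\Z/2\oplus\Z/2)/\langle(1,1)\rangle\cong\Z/2.
\]
In case (a) this class vanishes, because $\rho_1$ lifts to $\widetilde A_d$.

In case (b) we can make it vanish. Take a boundary circle with monodromy $(u,u)$, where $u$ is an even fixed point free involution. Write $u=(12)(34)u'$ and put $v=(13)(24)$. The lifts of $(12)(34)$ and $v$ to $\widetilde A_d$ anticommute, while the lifts of the disjoint even permutations $u'$ and $v$ commute. So the torus defined by the commuting pair $(u,u),(1,v)$ is non-zero in $H_2(X,D)$. Inserting this torus, cut open, along the boundary circle changes the fundamental class without changing $(\rho_1,\rho_2)$.

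In degree two, relative oriented bordism agrees with homology. Hence there is a compact oriented $3$-manifold $Y$ with $\partial Y=B^\circ\cup B'$, and an extension $Y\to X$ that sends $B'$ into $D$. After discarding components, removing a ball and attaching $1$-handles along $B'$ as necessary, we may assume that $Y$ and $B'$ are connected and non-empty.

Choose a Heegaard splitting of this cobordism, relative to $\partial B^\circ$. Its middle surface $T$ is obtained from $B^\circ$ by attaching tubes, and also from $B'$ by attaching tubes. After stabilising, we may assume that the first collection consists of $q$ tubes, with $q$ as in Step 2. We then identify $T$ with $B^*$ minus the cone discs, so that the tubes are the new handles. Restricting $Y\to X$ to $T$ gives smooth actions $\rho_1',\rho_2'$ of $\pi_1B^*$.

The meridians of each collection of tubes have connected complement in $T$. They bound discs in $Y$, so both actions are trivial on them. Off the first collection of meridians, $\rho_i'$ agrees with $\rho_i^*$. Off the second collection, $\rho_1'$ and $\rho_2'$ agree after a conjugation, because $B'$ maps into $D$. By Step 1, the four actions $\rho_1^*,\rho_1',\rho_2',\rho_2^*$ define surfaces of the same class. Therefore $[F_1]=[F_2]$.
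\end{proof}

\begin{proof}[Proof of Theorem~\ref{hurwitz}]
For a finite smooth $\Delta$-set $X$, let $F_X$ be the associated surface. Its Euler characteristic is $-|X|/42$, so $84$ divides $|X|$. Since $\Delta$ is perfect, all its permutation actions are even.

We first claim that
\begin{equation}\label{mult}
[F_{X\times Y}]=|Y|\,[F_X]\qquad\text{for every finite $\Delta$-set $Y$ with $|Y|\geq8$.}
\end{equation}
In a central extension of $\Delta$ by $\{\pm1\}$, the elements $b,c$ have unique lifts $\tilde b,\tilde c$ of orders $3$ and $7$. The extension is determined by the sign $(\tilde b\tilde c)^2=\pm1$. So it is either split, or isomorphic to the preimage of $\Delta$ in $\mathrm{SL}_2(\mathbb R)$. Both extensions split over every cocompact torsion-free subgroup, since such Fuchsian groups lift to $\mathrm{SL}_2(\mathbb R)$. Hence the action on $Y$ of the fundamental group of each component of $F_X$ lifts to $\widetilde A_{|Y|}$. Lemma~\ref{stable}(a) now gives \eqref{mult}.

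By the theorem of Liebeck and Shalev, for every large $j$ there is a transitive $\Delta$-set $Y_j$ of size $j$ on which $a,b,c$ each fix at most six points. The associated orbifold $B_j$ has a bounded number of cone points, so its genus is at least $2$ for large $j$. If $j$ is odd, then $a$ has a fixed point, and $B_j$ has a cone point of order $2$.

Let $X_1,X_2$ be smooth $\Delta$-sets of the same size. The surface $F_{X_i\times Y_j}$ is the cover of $B_j$ defined by restricting $X_i$ to $\pi_1B_j$. By Lemma~\ref{stable}(b) and \eqref{mult}, we have $j[F_{X_1}]=j[F_{X_2}]$ for all large odd $j$. Using two consecutive odd values of $j$, we get $[F_{X_1}]=[F_{X_2}]$.

By the existence theorem of Edmonds, Ewing and Kulkarni \cite{EEK}, the closed non-orientable surface of Euler characteristic $-1$ can be tiled by six regular hyperbolic heptagons, with three at each vertex. Its orientation cover $F_0$ is a degree $84$ cover of $O$. Embed $F_0$ in a closed orientable hyperbolic $3$-manifold, cut along it, and close up one side by the deck involution. This shows that $[F_0]=0$.

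Any surface $F_X$ has the same degree as $|X|/84$ copies of $F_0$. Hence $[F_X]=0$, and Lemma~\ref{zero} completes the proof.
\end{proof}

\subsection{Counting surfaces}
We now prove Theorem~\ref{count}. It suffices to count surfaces of genus exactly $g$, since summing over smaller genera does not affect the estimates. Put $t=2g-2$.

Fix a cocompact Fuchsian group $\Gamma$ of signature $(h;m_1,\dots,m_r)$, and put
\[
\mu=-\chi(\Gamma)=2h-2+\sum_i(1-1/m_i).
\]
Its surface subgroups of genus $g$ have index $d=t/\mu$, and come from smooth actions. For the fixed point free classes $C_i$, Stirling's formula gives $|C_i|=(d/e)^{d(1-1/m_i)}e^{o(d)}$. Dividing \eqref{ls} by $(d-1)!$, we see that the number of these subgroups is at most
\begin{equation}\label{each}
(d/e)^{\mu d}\,e^{o(d)}=\Big(\frac{t}{e\mu}\Big)^{t}e^{o(t)}.
\end{equation}

For $\Gamma=\Delta$ we have $\mu=1/42$ and $d=84(g-1)$, and all three classes are even. So \eqref{each} is attained by alternating subgroups. By Lemma~\ref{rigid}, two of these give isometric surfaces only if they are conjugate in the normaliser of $\Delta$, which contains $\Delta$ with index $2$. Hence there are $(42t/e)^te^{o(t)}$ isometry classes of genus $g$ surfaces covering $O$. All of them bound, by Theorem~\ref{hurwitz}.

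Any other arithmetic surface of genus $g$ comes from a subgroup of the orientation-preserving part $\Gamma$ of a maximal arithmetic lattice in $\Isom(\HH^2)$. Here $\Gamma$ is not conjugate to $\Delta$, so $1/24\leq\mu\leq t$ by the classical list of smallest signatures.

By \cite[Theorem 1.6]{BGLS}, there are only $e^{o(t)}$ such groups $\Gamma$ up to conjugacy. By \cite[Theorem 1.7]{BGLS}, each has at most $(c_0d)^{\mu d}=(c_0t/\mu)^t$ subgroups of index $d=t/\mu$, where $c_0$ is an absolute constant. The groups with $\mu\geq c_0$ therefore contribute at most $t^te^{o(t)}$ surfaces. There are only finitely many groups with $\mu<c_0$, and by \eqref{each} they contribute at most $(24t/e)^te^{o(t)}$ surfaces.

Thus at most $(24t/e)^te^{o(t)}$ arithmetic surfaces of genus $g$ fail to cover $O$, while $(42t/e)^te^{o(t)}$ do cover it. Since $24/42=4/7$, both assertions of Theorem~\ref{count} follow. \qed

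\end{document}
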